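\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\J}{\mathcal J}
\newcommand{\W}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\title[Universality for multiple end solutions]{Disconnectedness, degeneracy and universality for multiple end solutions to the Allen-Cahn equation on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every even double well potential $F$, the four ended solutions of $\Delta u=F'(u)$ in $\R^2$ are nondegenerate and form a connected family. It has been an open question whether the same holds for solutions with $2k$ ends. We show that both properties fail for every $k\ge3$. After a $C^1$ small change of any given potential, the moduli space modulo rigid motions can have any number of compact components, or an isolated point. For large $k$ its topology is unrestricted: every finitely presented group is the fundamental group of a compact component. Along the way we prove, for every potential and every $k$, that the $2k$-ended solution with dihedral symmetry is nondegenerate.
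\end{abstract}

\maketitle

\section{Introduction}
\subsection{Multiple end solutions of the Allen-Cahn equation in $\R^2$}

We are concerned with the global structure of the set of solutions with finitely many ends of
\begin{equation}\label{AC}
\Delta u=F'(u)\quad\text{in }\R^2 .
\end{equation}
The potential belongs to the class $\W$ of smooth even functions such that
\[
F(1)=0,\qquad F'<0\text{ on }(0,1),\qquad F'>0\text{ on }(1,\infty),\qquad F''(0)<0<F''(1).
\]
The standard example is $\frac14(1-u^2)^2$. We write $H$ for the odd solution of $H''=F'(H)$ with $H(\pm\infty)=\pm1$.

Let us recall the definition of the moduli space from \cite{dKP}. Take $2k$ oriented lines $\lambda_j=r_je_j^\perp+\R e_j$, where $k\ge2$, $e_j=(\cos\theta_j,\sin\theta_j)$ and $\theta_1<\dots<\theta_{2k}<\theta_1+2\pi$. Let $\theta_\lambda$ be half of the smallest angle between consecutive directions. Outside a large disc, choose a partition of unity $\{\mathbb I_j\}$ with bounded derivatives, with $\mathbb I_j$ supported within bounded distance of the region closest to the $j$-th half line. Put
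\[
u_\lambda(x)=\sum_{j=1}^{2k}(-1)^j\,\mathbb I_j(x)\,H(x\cdot e_j^\perp-r_j).
\]
The space $\M_{2k}(F)$ of \emph{$2k$-ended solutions} consists of the solutions of \eqref{AC} with $u-u_\lambda\in W^{2,2}(\R^2)$ for some $\lambda$. It carries the topology of the pair $(u-u_\lambda,\lambda)$. Its quotient by orientation preserving rigid motions is denoted by $\Mb_{2k}(F)$. By \cite{KLP1,WW}, the multiple end solutions are exactly the bounded nonconstant, nonplanar solutions of finite Morse index.

A solution is \emph{nondegenerate} if the kernel of $L=-\Delta+F''(u)$ contains no nonzero exponentially decaying function. Del Pino, Kowalczyk and Pacard \cite{dKP} proved that $\M_{2k}$ is a manifold of dimension $2k$ near such a solution. The expected dimension of $\Mb_{2k}$ is therefore
\[
d:=2k-3 .
\]

Three kinds of examples are known: the solution $U_k$ whose nodal set consists of $k$ lines meeting at equal angles \cite{DFP,ACM}, the solutions with almost parallel ends \cite{dKPW}, and the solutions glued along generic arrangements of lines \cite{KLPW}. The program of classifying all of $\M_{2k}$ was set out in \cite{dKP,KLP1}. For $k=2$ it was carried out by Kowalczyk, Liu and Pacard \cite{KLP1,KLP2}, using a symmetry theorem of Gui \cite{Gui}. They showed that for \emph{every} $F\in\W$ all four ended solutions are nondegenerate, that no component of $\Mb_4$ is compact, and finally that $\Mb_4$ is connected.

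For $k\geq 3$ a complete answer is known only for the integrable sine-Gordon potential, where Liu and Wei \cite{LW} showed that all solutions are nondegenerate and form one connected family. They list as open problems, for general potentials, whether the elements of $\M_{2k}$ are nondegenerate and whether $\M_{2k}$ is connected.

We answer both questions in the negative, already for six ends. We say that $F$ is \emph{$\eta$-close} to $F_0$ if $F\in\W$, $F=F_0$ outside $(-\eta,\eta)$, and $\|F-F_0\|_{C^1}<\eta$. We say that a closed manifold is \emph{realized} in $\Mb_{2k}(F)$ if it is diffeomorphic to an open and closed subset consisting of nondegenerate solutions.

\begin{theorem}\label{main}
Let $k\ge3$, $F_0\in\W$ and $\eta>0$.
\begin{itemize}
\item[(a)] Let $\sigma_0,\dots,\sigma_d\in C^\infty(\R)$, and assume that $\{s\in\R^{d+1}:\sum\sigma_i(s_i)=0\}$ is a compact regular level set. Then it is realized in $\Mb_{2k}(F)$ for some $F$ which is $\eta$-close to $F_0$. In particular $\Mb_{2k}(F)$ can have arbitrarily many components diffeomorphic to $S^{2k-3}$.
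\item[(b)] For some $F$ which is $\eta$-close to $F_0$, the space $\Mb_{2k}(F)$ has an isolated point. The corresponding solution is degenerate, and its only deformations are rigid motions.
\end{itemize}
\end{theorem}

When the number of ends is large, the restriction to separated variables disappears.

\begin{theorem}\label{univ}
Let $f\in C^\infty(\R^n)$ have $0$ as a regular value, and let $\{f\le0\}$ be compact. There is $k_0$ such that for all $k\ge k_0$, $F_0\in\W$ and $\eta>0$ the manifold
\[
\Sigma_f=\{(y,z)\in\R^n\times\R^{2k-2-n}:\ f(y)+|z|^2=0\}
\]
is realized in $\Mb_{2k}(F)$ for some $F$ which is $\eta$-close to $F_0$.
\end{theorem}

\begin{corollary}\label{groups}
Let $Z$ be a finite connected simplicial complex and let $l\ge1$. For all large $k$ there is $F\in\W$ such that a compact component of $\Mb_{2k}(F)$ admits a map to $Z$ inducing isomorphisms on $\pi_1,\dots,\pi_l$. In particular every finitely presented group is the fundamental group of such a component.
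\end{corollary}

Thus the classification in \cite{KLP2}, which is independent of the potential, has no counterpart for more ends. Our perturbations are not small in $C^2$, and we do not decide whether $\M_{2k}$ is connected for the quartic potential itself. The next result, on which the constructions rest, does apply to that potential. For $k=2$ the nondegeneracy is due to Kowalczyk and Liu \cite{KL}. We identify $\R^2$ with $\mathbb C$.

\begin{theorem}\label{dihedral}
For every $F\in\W$ and $k\ge2$ the solution $U_k$ is nondegenerate, and
\begin{equation}\label{jet}
u\longmapsto\big(u(0),\ \partial_zu(0),\dots,\partial_z^{k-1}u(0),\ \Re\partial_z^ku(0)\big)\in\R^{2k}
\end{equation}
is a system of coordinates on $\M_{2k}(F)$ near $U_k$.
\end{theorem}

The classification program was guided by minimal surfaces, with multiple end solutions playing the part of singly periodic surfaces with Scherk ends. The result of \cite{KLP2} corresponds to the theorem of Meeks and Wolf \cite{MW}. For $2k$ ends and genus zero, P\'erez and Traizet \cite{PT} proved that the only examples are Karcher's saddle towers, a connected family with $2k-3$ parameters. Our results show that this analogy stops at four ends. Theorem \ref{univ} is closer in spirit to the universality theorems of algebraic geometry \cite{V}.

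We now outline the proofs. Suppose that $u_0$ has a nondegenerate critical point with value $c$. We change $F'$ by an amount of order $1/|\log\ve|$ on an interval of length of order $\ve$ around $c$. The perturbation averages out along the level set $\{u_0=c\}$, except at the critical point, where it acts as a nonlinear point charge. The logarithmic scaling is that of two dimensional point interactions in quantum mechanics \cite{AGHH}. As a result, the critical value seen from a distance becomes an essentially arbitrary function of the true critical value (Sections \ref{sec profile} and \ref{sec proof}).

Suppose next that $u_0$ has $d+1$ critical values, any $d$ of which are coordinates on $\Mb_{2k}$. The linear relation between their differentials then turns into the equation $\sum\sigma_i(s_i)=0$. A four ended solution has just one critical point, so this cannot happen for $k=2$. For $k\ge3$ we find suitable solutions near $U_k$, using Theorem \ref{dihedral}, which is proved in Section \ref{sec nodal}. Theorem \ref{univ} follows by applying the same perturbation a second time, at the degenerate solution of Theorem \ref{main}(b) (Section \ref{sec end}).

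\section{Preliminaries}

\subsection{Refined asymptotics and linear theory}

Let $u\in\M_{2k}(F)$, and let $\mu>0$ be the gap between $0$ and the rest of the spectrum of $-\partial_t^2+F''(H)$. For $\gamma>0$ define spaces $\X$ and $\Y$ by
\[
\|w\|_\X^2=\sum_{n\in\mathbb Z^2}e^{2\gamma|n|}\|w\|^2_{W^{1,4}(B(n,1))},\qquad
\|h\|_\Y^2=\sum_{n\in\mathbb Z^2}e^{2\gamma|n|}\|h\|^2_{W^{-1,4}(B(n,1))}.
\]
Put $L^2_\gamma=e^{-\gamma|x|}L^2$. Then $\X\subset L^2_\gamma\subset\Y$, and $1-\Delta:\X\to\Y$ is an isomorphism for $\gamma<1$. On a disc, $L^{4/3}\subset W^{-1,4}$.

Let $(s_j,t_j)$ be coordinates along and across $\lambda_j$. Choose cutoff functions $\chi_j$ with disjoint supports, which vanish on a large disc, are homogeneous of degree zero near infinity, and there equal $1$ on the cone of half angle $\theta_\lambda/2$ around $e_j$. Let $\mathfrak D$ be the $4k$-dimensional span of the functions $\chi_jH'(t_j)$ and $\chi_js_jH'(t_j)$.

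\begin{lemma}[\cite{dKP}]\label{linear}
There is $\gamma_*\in(0,1)$, depending only on positive lower bounds for $\mu$ and $\theta_\lambda$, such that for $0<\gamma<\gamma_*$:
\begin{itemize}
\item[(i)] $u-u_\lambda$ and its derivatives are $O(e^{-3\gamma|x|})$.
\item[(ii)] $L:\X\to\Y$ is Fredholm, and its kernel $K$ is the space of exponentially decaying solutions of $L\phi=0$.
\item[(iii)] $L:\X\oplus\mathfrak D\to\Y$ has range $K^\perp$. Its kernel $\J$ is independent of $\gamma$ and has dimension $2k+\dim K$.
\end{itemize}
\end{lemma}

This is the theory of \cite[Theorem 2.1, Lemma 4.2, Section 8]{dKP}; for the rates see also \cite[Section 2]{KLP2}. It is formulated there in weighted $W^{2,2}$ spaces, so let us indicate how the present form is obtained.

With either weight $e^{\pm\gamma|x|}$, the limits of $L$ at infinity are invertible, by Fourier transform along the ends. So $L$ is Fredholm on the decaying and on the growing space, with kernel and cokernel constant on the interval of admissible $\gamma$. The linear decomposition lemma of \cite{dKP} says that a solution in the growing space, with decaying right hand side, decays modulo $\mathfrak D$. Hence the operator in (iii) has the same kernel and cokernel as $L$ on the growing space, and that cokernel is dual to $K$. If $i$ is its index, the index on the decaying space is $i-4k$, and it is $-i$ by duality. Thus $i=2k$. To pass to $\X$ and $\Y$, note that $h-L(1-\Delta)^{-1}h\in L^2_\gamma$ for $h\in\Y$.

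We call the elements of $\J$ \emph{Jacobi fields}. Those generated by rigid motions vanish at every critical point of $u$.

\subsection{Local coordinates and changes of the potential}\label{sec chart}

Fix $u_0\in\M_{2k}(F)$ with lines $\lambda$. For small $a\in\R^{4k}$, let $\lambda+a$ be obtained by adding $a$ to the parameters $(r_j,\theta_j)$. Let $R_j(a)$ be a rigid motion taking $\lambda_j$ to $(\lambda+a)_j$, smooth in $a$, with $R_j(0)=\mathrm{id}$. Set
\[
\Phi_a(x)=x+\sum_j\chi_j(x)(R_j(a)x-x),
\]
and let $g_a$ be the pullback of the Euclidean metric by $\Phi_a$. It depends smoothly on $a$ in the uniform $C^m$ norms, and it is Euclidean far out on the cones around the ends. We always arrange that $\Phi_a=\mathrm{id}$ near the critical points under consideration.

Let $\Theta$ be an odd diffeomorphism of $\R$, close to the identity in $C^1$ and equal to it outside a compact subset of $(-1,1)\setminus\{0\}$. Define
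\[
F_\Theta(\Theta(v))=\Theta'(v)^2F(v),\qquad \beta=\Theta''/\Theta' .
\]
Then $F_\Theta'\circ\Theta=\Theta'(F'+2\beta F)$, and for $u=\Theta(v)$ we have
\[
\Delta u-F_\Theta'(u)=\Theta'(v)\big[\Delta v-F'(v)-\beta(v)\big(2F(v)-|\nabla v|^2\big)\big].
\]
Assume that $F_\Theta\in\W$. Its heteroclinic is $\Theta\circ H$. The gap $\mu$ is the Poincar\'e constant of the measure $H'^2dt$, so it changes little, and one value of $\gamma$ serves all these potentials. The function $u=\Theta(u_0+w)\circ\Phi_a^{-1}$ solves \eqref{AC} for $F_\Theta$ if and only if
\begin{equation}\label{chart}
\Delta_{g_a}v-F'(v)=\beta(v)\big(2F(v)-|\nabla v|^2_{g_a}\big),\qquad v=u_0+w .
\end{equation}
Both sides are smooth maps of $(a,w)\in\R^{4k}\times\X$ into $\Y$. The differential of the left side at $0$ is $-A$, where
\[
A(a,w)=L(w-Z_a\cdot\nabla u_0),\qquad Z_a=\tfrac{d}{dt}\Phi_{ta}|_{t=0}.
\]
Modulo $\X$, the functions $Z_a\cdot\nabla u_0$ span $\mathfrak D$.

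Let $\mathfrak a\subset\R^{4k}$ be a complement of the three dimensional tangent space to the orbit of $\lambda$ under rigid motions, and put $E=\mathfrak a\times\X$. By Lemma \ref{linear}, $A:E\to\Y$ has range $K^\perp$, and its kernel $T$ satisfies
\[
\dim T=d+\dim K .
\]
The space $T$ represents $\J$ modulo rigid motions, and $K$ corresponds to $a=0$. For $P=(a,w)\in T$ and a critical point $x$ we write $P(x)=w(x)$.

We call a critical point $x$ of $u_0$ \emph{simple} if $D^2u_0(x)$ is invertible, $u_0(x)>0$, and $x$ is the only critical point in $\{|u_0|=u_0(x)\}$.

\begin{lemma}\label{slice}
Suppose $u_0$ has at least two simple critical points. Then the solutions $(a,w)\in E$ of \eqref{chart} with $|a|+\|w\|_\infty$ small are mapped homeomorphically onto an open subset of $\Mb_{2k}(F_\Theta)$. The smallness is uniform for $\Theta$ close to the identity in $C^1$.
\end{lemma}

\begin{proof}
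By Lemma \ref{linear}(i), every solution with lines $\lambda+a$ comes from some $w\in\X$. Convergence of $(a,w)$ clearly implies convergence in $\M_{2k}$.

Conversely, let $u_n\to u$ in $\M_{2k}$. Then $a_n\to a$, and $h_n=u_n\circ\Phi_{a_n}-u\circ\Phi_a\to0$ uniformly. The function $h_n$ solves the linearized equation at $u$ up to an error of size $o(1)\|h_n\|_\X+O(|a_n-a|)$ in $\Y$. By Lemma \ref{linear}(ii), $h_n\to0$ in $\X$.

Every solution with lines near $\lambda$ is brought to $a\in\mathfrak a$ by a unique small rigid motion, which depends continuously on the lines. It remains to exclude identifications by large motions. Rigid motions act properly on configurations of lines which are not all parallel. So a motion relating two of our solutions is close to one that fixes $u_0$. The latter fixes two simple critical points and is the identity.
\end{proof}

\subsection{Summary of the properties of the dihedral solution}\label{sec U}

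Write $U=U_k$ and, in polar coordinates,
\[
S=\{0<\theta<\pi/k\},\qquad S'=\{|\theta|<\pi/2k\}.
\]
The solution $U\in\M_{2k}$ is positive in $S$ and odd across each of the \emph{nodal rays} $\theta=j\pi/k$; see \cite{ACM,dKP}. The sector $S$ is a Lipschitz epigraph in the direction $e$ of its bisector. By \cite{BCN}, the Dirichlet problem for \eqref{AC} in $S$ has only one bounded positive solution, and
\[
\partial_eU>0\quad\text{in }S.
\]
By Hopf's lemma this also holds on $\partial S\setminus\{0\}$. So the origin is the only critical point of $U$.

By uniqueness, $U$ is the limit of the positive minimizers of the energy in $S\cap B_R$. After Steiner symmetrization in $\theta$, these are even about the bisector and monotone on either side of it. The strong maximum principle then gives
\[
\partial_\theta U>0\quad\text{in }S'.
\]

We use the classical local description of solutions of $\Delta\phi=V\phi$ in the plane \cite{Ch}. At a zero, the leading Taylor term is a harmonic polynomial, and the nodal set is homeomorphic to that of this polynomial. In particular $U=c\Im z^k+O(|z|^{k+1})$ with $c>0$.

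\section{The nodal sets of Jacobi fields}\label{sec nodal}

In this section $\J$ is the space of Jacobi fields of $U$. It is invariant under rotation by $\pi/k$ and under $\theta\mapsto-\theta$. Nodal domains and an exterior supersolution were used for four ends in \cite{KL,KLP1}. Here we combine them with a count of sign changes, as in the theory of variation diminishing kernels.

\begin{lemma}\label{domains}
Let $D$ be a nodal domain of $\phi\in\J$. Then $D\not\subset S$. If $D\subset S'$, then either $D=S'$ or $D$ contains all distant points of the ray $\theta=0$.
\end{lemma}

\begin{proof}
Near the $j$-th end, $\phi=(\alpha s_j+\alpha')H'(t_j)+O(e^{-\gamma|x|})$ for some constants $\alpha,\alpha'$. The function $H'$ decreases in $|t_j|$. So the distant points at which $|\alpha s_j+\alpha'|H'(t_j)>Ce^{-\gamma s_j}$ belong to the same nodal domain as the distant part of the ray. Hence, if $D$ contains the distant part of no nodal ray, $\phi$ decays exponentially on $D$.

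Let such a $D$ lie in $\Omega$, where $\Omega=S$ or $\Omega=S'$. Then $\phi1_D\in H^1_0(\Omega)$, and the quadratic form of $L$ vanishes on it. This form is nonnegative on $H^1_0(\Omega)$, because $L$ has a positive solution in $\Omega$. Thus $\phi1_D$ solves the equation in $\Omega$, and $D=\Omega$.

If $\Omega=S$, Green's formula gives $\int_{\partial S}\partial_eU\,\partial_\nu\phi=0$. This contradicts Hopf's lemma.
\end{proof}

In particular, a Jacobi field which is odd across every nodal ray is zero.

\begin{proposition}\label{order}
If $\phi\in\J$ and $\phi=O(|z|^{k+1})$ at the origin, then $\phi=0$.
\end{proposition}

\begin{proof}
Suppose that the space $\J_0$ of such fields is not trivial.

\noindent{\bf Step 1.}
Not all elements of $\J_0$ are odd in $\theta$, since they would then be odd across every nodal ray. So the subspace of even elements is nontrivial. On it, the operator
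\[
\phi\longmapsto\tfrac12\big(\phi(r,\theta+\pi/k)+\phi(r,\theta-\pi/k)\big)
\]
is symmetric and of norm at most one in $L^2(B_1)$. Let $\phi$ be an eigenvector, with eigenvalue $2\kappa-1$, where $0\le\kappa\le1$. Put
\[
\psi(r,\theta)=\tfrac12\big(\phi(r,\theta)+\phi(r,\theta-\pi/k)\big).
\]
Consider the sector $C=\{r>0,\ 0\le\theta\le\pi/2k\}$, with sides $\ell_0=\{\theta=0\}$ and $\ell_1=\{\theta=\pi/2k\}$. Then $\phi$ is even across $\ell_0$, $\psi$ is even across $\ell_1$, and
\begin{equation}\label{sides}
\psi=\kappa\phi\ \text{ on }\ell_0,\qquad\psi=\phi\ \text{ on }\ell_1.
\end{equation}
The leading term of $\phi$ is a multiple of $r^m\cos m\theta$ with $m>k$. So $\phi$ changes sign in $C$ near the origin. From now on nodal domains are taken relative to $C$. By reflection and Lemma \ref{domains}:
\begin{itemize}
\item[(A)] every nodal domain of $\psi$ meets $\ell_0$;
\item[(B)] every nodal domain of $\phi$ meets $\ell_1$, except possibly one which contains the distant part of $\ell_0$.
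\end{itemize}
Since $\phi$ has at least two nodal domains, (B) and \eqref{sides} show that $\psi\not\equiv0$. Then (A) gives $\kappa>0$. Like $\phi$, the field $\psi$ changes sign in $C$ near the origin.

\noindent{\bf Step 2.}
By evenness and the local description of zeros, the zeros of $\phi$ on $\ell_0$ and of $\psi$ on $\ell_1$ have no finite accumulation point. Let $I_1<I_2<\cdots$ be the maximal intervals of $\ell_0$ on which $\phi$ does not change sign, and $J_1<J_2<\cdots$ those of $\ell_1$. By \eqref{sides} they are the same for $\psi$.

We claim that a nodal domain of $\psi$ which meets $J_n$ meets $\ell_0$ only in $\bigcup_{m>n}I_m$. There is a nodal domain $D_0$, containing a small sector at the origin, whose sign is opposite to the sign on $J_1$. By (A) it contains an arc from the origin to $\ell_0$. An arc from $J_1$ to $\ell_0$ on which $\psi\ne0$ cannot cross the first arc. So it ends further out, and, since the signs differ, in a later interval. In the same way an arc from $J_n$ ends in a later interval than an arc from $J_{n-1}$. This proves the claim.

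Similarly, if $I_n$ is not the last interval, a nodal domain of $\phi$ which meets $I_n$ meets $\ell_1$, and only in $\bigcup_{m>n}J_m$. We need only check that the exceptional domain in (B) is neither the analogue of $D_0$ nor a domain meeting such an $I_n$. If it were, an arc in it leading to the distant part of $\ell_0$ would separate $I_1$, respectively $I_{n+1}$, from $\ell_1$. This would give a second exception to (B).

If there were exactly $p$ intervals $I_n$, the first claim would allow at most $p-1$ intervals $J_n$, while the second would require at least $p$. Hence both families are infinite. In particular the components of $\phi$ and $\psi$ in $\mathfrak D$ vanish along $\ell_0$, and both functions are $O(e^{-\gamma r})$ in $C$.

\noindent{\bf Step 3.}
Take the $\chi_j$ symmetric, and take $0<\sigma<\gamma$ small. As in \cite[Proposition 3.1]{KLP1}, put
\[
W=\sum_j\chi_j(1-e^{-\sigma s_j})H'(t_j)+\alpha e^{-\sigma r}.
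\]
For large $r$,
\[
LW\ge\sigma^2e^{-\sigma r}\sum_j\chi_jH'(t_j)+\alpha\big(F''(U)-\sigma^2\big)e^{-\sigma r}-O(e^{-\gamma r}).
\]
Where $F''(U)<F''(1)/2$, the sum on the right is bounded below by a positive constant. So for small $\alpha>0$ we have $W>0$ and $LW>0$ outside a disc. Moreover $W$ is even across $\ell_0$ and $\ell_1$, and $\phi/W$ and $\psi/W$ tend to zero at infinity in $C$.

A nodal domain of $\psi$ cannot meet two intervals $J_n$, since it would separate an intermediate one from $\ell_0$. Likewise a nodal domain of $\phi$ meets at most one $I_n$. Only finitely many nodal domains meet a given disc. So for large $n$ the domains considered in Step 2 lie in the region where $W$ is a supersolution.

Let $a_n$ and $b_n$ be the suprema of $|\phi|/W$ on $\bigcup_{m\ge n}I_m$ and on $\bigcup_{m\ge n}J_m$. We apply the maximum principle to $\phi/W$ on nodal domains reflected across $\ell_0$, and to $\psi/W$ on nodal domains reflected across $\ell_1$. For large $n$ this gives
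\[
a_n\le b_{n+1}\le\kappa a_{n+2}\le a_{n+2}.
\]
This is impossible, since $a_n>0$ and $a_n\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dihedral}]
The projection of $\phi\in\J$ onto the fields which are odd across every nodal ray does not change $\Im\partial_z^k\phi(0)$. So this number is zero. If \eqref{jet} also vanishes on $\phi$, then the leading Taylor term of $\phi$, being harmonic, has degree greater than $k$. By Proposition \ref{order}, $\phi=0$.

Thus \eqref{jet} is injective on $\J$, which has dimension $2k+\dim K$. Hence $K=0$, and \eqref{jet} is an isomorphism on the tangent space $\J$.
\end{proof}

\section{Asymptotic profile of a solution near its critical points}\label{sec profile}

\subsection{A polynomial model}

From now on $k\ge3$. Let $\mathcal H$ be the $d$-dimensional space of real harmonic polynomials of degree at most $k-2$. In this subsection $z=x+iy$. Consider
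\[
v_0(z)=-\tfrac12y^2+\tfrac1k\Im z^k .
\]
Its critical points solve $z^{k-1}=y$. Apart from $0$ there are $k-2$ of them, which we call \emph{outer}:
\[
z=re^{i\theta},\qquad\theta=\frac{m\pi}{k-1},\qquad r^{k-2}=(-1)^m\sin\theta>0 .
\]
At these points
\begin{equation}\label{outer}
\det D^2v_0=-(k-1)(k-2)\sin^2\theta\ne0,\qquad\Im z^{k-2}=-\sin^2\theta\ne0 .
\end{equation}

Near $0$ the equation $\partial_yv_0=0$ defines a curve $\mathcal C$, given by a series $y=x^{k-1}+\cdots$ with rational coefficients. Along $\mathcal C$ the function $\Re z^j$ vanishes to order exactly $j$, and $\Im z^j$, for $j\ge1$, to order exactly $j+k-2$. So the standard basis of $\mathcal H$ has orders $0,1,\dots,d-1$, the last being that of $\Im z^{k-2}$. The function $\partial_xv_0=\Im z^{k-1}$ has order $d$.

Add to $v_0$ a small $h\in\mathcal H\oplus\R\Im z^{k-1}$ with $h(0)=0$. On the perturbed curve $\{\partial_y(v_0+h)=0\}$, the function $\partial_x(v_0+h)$ is a unit times a monic polynomial in $x$ of degree $d$. Its first variation in $h$ is the derivative of $h|_{\mathcal C}$, and these derivatives have all the orders $0,\dots,d-1$. So the coefficients of the monic polynomial are local analytic coordinates on the space of such $h$.

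Hence for small $p\in\R^d$ there is $v_p=v_0+h_p$, analytic in $p$, whose critical points near $0$ are points $z_1,\dots,z_d$ with $\Re z_i=p_i$. We call these \emph{inner}. They are analytic in $p$, and
\begin{equation}\label{logs}
L_{il}:=\log|z_i-z_l|=\log|p_i-p_l|+\text{an analytic function of }p\qquad(1\le i\ne l\le d).
\end{equation}
We take the $p_i$ distinct. Then $v_p$ has exactly $3k-5$ critical points, all nondegenerate. This is the largest number allowed by \cite{KS}; that it can be attained was first shown in \cite{Ge}. Let $z_0$ be one of the outer points.

\begin{lemma}\label{circuit}
For small $p$, evaluation at any $d$ of the points $z_0,\dots,z_d$ is an isomorphism $\mathcal H\to\R^d$.
\end{lemma}

\begin{proof}
Written with divided differences, vanishing at $m$ inner points becomes, as $p\to0$, vanishing to order $m$ at $0$ along $\mathcal C$. For $m=d$ this leaves only $0\in\mathcal H$. For $m=d-1$ it leaves the multiples of $\Im z^{k-2}$, and this function is nonzero at $z_0$ by \eqref{outer}.
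\end{proof}

So there is a unique relation $\sum_{i=0}^d\nu_ih(z_i)=0$ on $\mathcal H$ with $\nu_0=1$, and all $\nu_i$ are nonzero. For $0\le a\le d$ define
\[
\psi_a=\log|z-z_a|-h_a,\qquad h_a\in\mathcal H,\qquad\psi_a(z_i)=0\ \text{ for }i\ne a .
\]
The relation applied to $h_i$ gives $\nu_ih_i(z_i)=-\sum_{a\ne i}\nu_a\log|z_i-z_a|$. Therefore $\sum_a\nu_ah_a$ vanishes at every $z_i$, and
\begin{equation}\label{sum}
\sum_a\nu_a\psi_a=\sum_a\nu_a\log|z-z_a| .
\end{equation}
The next lemma is needed only for Theorem \ref{univ}.

\begin{lemma}\label{generic}
Let $n,M\ge1$, and let $N$ be the dimension of the space of forms of degree $M$ on $\R^n$. If $k$ is large, there are outer points $\zeta_1,\dots,\zeta_N$ other than $z_0$, and arbitrarily small $p$, such that
\begin{itemize}
\item[(i)] $\sum_{a=0}^d\nu_a\psi_a(\zeta_j)\ne0$ for every $j$;
\item[(ii)] the polynomials $\big(\sum_{a=1}^n\psi_a(\zeta_j)y_a\big)^M$, $1\le j\le N$, are linearly independent.
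\end{itemize}
\end{lemma}

\begin{proof}
At $p=0$ the arguments of consecutive outer points differ by at most $3\pi/(k-1)$. For large $k$ we can therefore choose the $\zeta_j$ with $\Re(\zeta_j\bar z_0)\le0$, so that $|\zeta_j-z_0|>|\zeta_j|$. We also require $n+N\le k-1$.

By \eqref{sum}, the number in (i) equals $\log|\zeta_j-z_0|-h(z_0)$, where $h\in\mathcal H$ interpolates $\log|z-\zeta_j|$ at the inner points. As $p\to0$, $h$ tends to the element of $\mathcal H$ which matches the first $d$ Taylor coefficients of $\log|\zeta_j|+\Re\log(1-z/\zeta_j)$ along $\mathcal C$. The outer points of $v_0$ are algebraic numbers, so the limit of the number in (i) is
\[
\log\frac{|\zeta_j-z_0|}{|\zeta_j|}+\text{an algebraic number}.
\]
This is nonzero by the Hermite-Lindemann theorem. Thus (i) holds for all small $p$.

For (ii), fix $1\le a\le n$, and let $\{h_{ai}\}_{i\ne a}$ be the Lagrange basis of $\mathcal H$ for the points $z_i$, $i\neq a$. Then
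\[
\psi_a(\zeta_j)=\log|\zeta_j-z_a|-\sum_{i\ne a}h_{ai}(\zeta_j)\log|z_i-z_a| .
\]
The matrix $(h_{ai}(\zeta_j))$, with $j\le N$ and $n<i\le d$, has rank $N$. Otherwise the evaluations on $\mathcal H$ at some $N+n\le k-1$ distinct points would be linearly dependent, contrary to Lagrange interpolation by complex polynomials.

Regard the $L_{il}$ in \eqref{logs} as independent variables. The variables $L_{ia}$ with $a\le n<i$ are all different. So the $nN$ numbers $\psi_a(\zeta_j)$ are given by a surjective affine map of the $L_{il}$, with coefficients meromorphic in $p$ near $0$. The determinant expressing (ii) is a nonzero polynomial in these $nN$ numbers, because $M$-th powers of linear forms span the forms of degree $M$. It is therefore a nonzero polynomial in the quantities $\log|p_i-p_l|$, with meromorphic coefficients.

Suppose it vanished on an open set of $p$. By analytic continuation around the complex hyperplanes $p_i=p_l$, it would still vanish after each logarithm is shifted by an arbitrary integer multiple of $2\pi i$. It would then be the zero polynomial, a contradiction.
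\end{proof}

\subsection{Solutions close to the dihedral solution}

\begin{proposition}\label{base}
Let $F\in\W$, $k\ge3$ and $\eta>0$. There is a nondegenerate $u_0\in\M_{2k}(F)$ with simple critical points $x_0,\dots,x_d$, whose values are less than $\eta$, such that evaluation at any $d$ of them is an isomorphism $T\to\R^d$.

Let $\sum\nu_iP(x_i)=0$ be the resulting relation on $T$. Let $\Psi_a$ solve $L\Psi_a=-2\pi\delta_{x_a}$, belong to $\X\oplus\mathfrak D$ away from $x_a$, and vanish at $x_i$ for $i\ne a$. If $k$ is as in Lemma \ref{generic}, $u_0$ can be chosen with further simple critical points $x_1^*,\dots,x_N^*$, with values less than $\eta$, such that (i) and (ii) of that lemma hold with $\Psi_a(x_j^*)$ in place of $\psi_a(\zeta_j)$.
\end{proposition}

The function $\Psi_a$ is unique up to Jacobi fields of rigid motions, so $\Psi_a(x_j^*)$ is well defined.

\begin{proof}
Fix $p$ as above. By Theorem \ref{dihedral}, for small $\rho>0$ there is a nondegenerate solution $u$, tending to $U$ as $\rho\to0$, with
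\begin{gather*}
F'(u(0))=-kc\rho^{k-2},\qquad\Re\partial_z^ku(0)=0,\\
\partial_z^ju(0)=kc\rho^{k-j}\partial_z^jv_p(0)\qquad(1\le j<k).
\end{gather*}
Here $u(0)$ is positive and of order $\rho^{k-2}$.

A derivative of order $j\ge3$ containing $\partial_z\partial_{\bar z}$ is a derivative of order $j-2$ of $F'(u)/4$. By induction on $j\le k$, all derivatives of order $j\ge1$ at $0$ are $O(\rho^{k-j})$, and these mixed ones are $O(\rho^{k-j+2})$. Since $\Delta v_p=-1$, Taylor's formula gives
\[
\frac{u(\rho z)-u(0)}{kc\rho^k}\longrightarrow v_p(z)\quad\text{in }C^2_{loc}.
\]
It also gives $|\nabla u(x)|\ge c'|x|^{k-1}-C\rho|x|^{k-2}$ for $\rho\le|x|\le r_0$, with fixed $c',r_0>0$. On $\{|u|\le\frac12\}\setminus B_{r_0}$ the gradient does not vanish, by Section \ref{sec U}. So the critical points of $u$ in $\{|u|\le\frac12\}$ correspond one to one to those of $v_p$. They are nondegenerate and have small positive values.

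For $h\in\mathcal H$, let $\phi_h$ be the Jacobi field of $u$ on which \eqref{jet} takes the same value as on $h(\cdot/\rho)$. The same Taylor argument gives $\phi_h(\rho z)=h(z)+O(\rho)$ locally. The statement about evaluation now follows from Lemma \ref{circuit}, and the relation $\nu$ converges to that of the model.

The operator $L$ has a right inverse which is bounded uniformly in $\rho$, since this holds at $U$. Correcting a cutoff of $\log|x-x_a|$, we obtain a solution of $L\Psi=-2\pi\delta_{x_a}$ such that $\Psi-\log|x-x_a|$ is bounded in $C^{1/2}$ near $0$. Thus
\[
\Psi(\rho z)=\log|z-z_a|+c_\rho+o(1),\qquad c_\rho=O(|\log\rho|).
\]
Subtracting $c_\rho\phi_1$, and then a suitable $\phi_h$, we get $\Psi_a(\rho z)\to\psi_a(z)$ away from $z_a$. So (i) and (ii) hold for small $\rho$.

Finally, the differential of a critical value on $\M_{2k}$ is evaluation at the critical point. These differentials are pairwise distinct, since $\mathcal H$ separates points. An arbitrarily small deformation of $u$ therefore has distinct critical values in $\{|u|\le\frac12\}$. The other properties are open.
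\end{proof}

\subsection{The reduced problem}

Let now $u_0\in\M_{2k}(F)$ be any solution, possibly degenerate, with simple critical points $x_1,\dots,x_r$, where $r\ge2$. Put $c_i=u_0(x_i)$ and $Q_i(z)=\frac12D^2u_0(x_i)(z,z)$. Given $G_i\in C_c^\infty(\R)$, define
\begin{equation}\label{mi}
m_i(s)=-\frac{F(c_i)}{2\pi}\lim_{R\to\infty}\int_{B_R}G_i'(Q_i(z)+s)\,dz .
\end{equation}
If $Q_i$ is definite, $m_i$ is a nonzero multiple of $G_i$. If $Q_i$ is indefinite, the image of Lebesgue measure on $B_R$ under $Q_i$ has density $C(R)-C'\log|t|+o(1)$, with $C'>0$. Then $m_i$ is a nonzero multiple of the Hilbert transform of $G_i$, and this transform is invertible on $H^3(\R)$. In both cases
\begin{equation}\label{dense}
\text{$m_i$ can approximate any smooth function in $C^2$ on a bounded interval.}
\end{equation}

Put $\delta=1/|\log\ve|$, and fix $G_*\in C_c^\infty(0,\min c_i)$ with $G_*\ge0$ and $G_*\not\equiv0$. Let $\Theta_\ve$ be the odd function with
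\[
\Theta_\ve'(v)=\exp\Big(\delta\ve\sum_iG_i\Big(\frac{v-c_i}\ve\Big)+t_\ve G_*(v)\Big),\qquad v\ge0,
\]
where $t_\ve=O(\ve^2)$ is determined by $\Theta_\ve(1)=1$. Set $F_\ve=F_{\Theta_\ve}$. The function $\beta$ is $O(\delta)$ and is supported in a fixed compact set on which $F'\ne0$. So $F_\ve\in\W$ for small $\ve$, and $F_\ve$ is $\eta$-close to $F$ if $\max c_i<\eta$.

\begin{proposition}\label{reduction}
Let $\Omega$ be a ball in $T\times\R^r$. For small $\ve$ there is a smooth map $\mathcal F_\ve:\Omega\to\R^r\times K^*$ whose zero set parametrizes an open subset of $\Mb_{2k}(F_\ve)$. A zero corresponds to a nondegenerate solution if and only if $D\mathcal F_\ve$ is onto there. As $\ve\to0$, $\mathcal F_\ve$ converges in $C^2(\Omega)$ to
\[
\mathcal F(P,s)=\Big(\big(s_i-m_i(s_i)-P(x_i)\big)_{i=1}^r,\quad\phi\mapsto\sum_i\phi(x_i)\,m_i(s_i)\Big).
\]
The construction is continuous in the $G_i$, and uniform when they vary in a bounded subset of a finite dimensional space.
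\end{proposition}

The next section is devoted to its proof.

\section{Proof of Proposition \ref{reduction}}\label{sec proof}

We look for solutions of \eqref{chart} of the form $\ve\xi$, with $\xi=(a,w)\in E$. We use the norm
\[
\|\xi\|_\ve=|a|+\|w\|_\infty+\delta^{-1/2}\ve^{1/4}\|w\|_\X ,
\]
and for test functions
\[
|\zeta|_\ve=\sup_{n\in\mathbb Z^2}e^{-\gamma|n|}\big(\|\zeta\|_{L^\infty(B(n,1))}+\delta^{-1/2}\ve^{1/4}\|\nabla\zeta\|_{L^4(B(n,1))}\big).
\]
\emph{All bounds on maps of $\xi$ are meant for the map and its first two derivatives, uniformly on sets which are bounded for $\|\cdot\|_\ve$.} On such sets Morrey's inequality gives
\begin{equation}\label{morrey}
\|\nabla w\|_{L^4}\le C\delta^{1/2}\ve^{-1/4},\qquad|w(x)-w(x')|\le C\delta^{1/2}\ve^{-1/4}|x-x'|^{1/2}.
\end{equation}

Let $D_0=2F(u_0)-|\nabla u_0|^2$. This quantity vanishes for planar solutions. So, decreasing $\gamma$ if necessary, $D_0$ and $\nabla D_0$ are $O(e^{-3\gamma|x|})$. Let $\beta_0$ be the odd function equal to $\delta\sum G_i'((v-c_i)/\ve)$ for $v\ge0$, and put
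\[
\mathcal N(w)=-\ve^{-1}\beta_0(u_0+\ve w)D_0 .
\]
This function is supported in $\mathcal S=\bigcup_i\{||u_0|-c_i|\le C\ve\}$. Since the $x_i$ are simple, $|\nabla u_0|\ge c\min(1,\operatorname{dist}(x,\{x_i\}))$ on $\mathcal S$. Hence $\mathcal S$ has area $O(\ve)$ in each dyadic annulus about $x_i$ of radius at most one, and in each unit disc away from the $x_i$. In an arbitrary unit disc its area is $O(\ve/\delta)$.

Equation \eqref{chart} takes the form
\begin{equation}\label{eq}
A\xi=\mathcal R(\xi),\qquad\|\mathcal R(\xi)-\mathcal N(w)\|_\Y=o(\delta).
\end{equation}
Indeed, $\mathcal R-\mathcal N$ consists of three terms. The quadratic remainder of the left side of \eqref{chart} is $O(\ve\|\xi\|_E^2)=O(\ve^{1/2})$. The term containing $t_\ve$ is $O(\ve)$. The last term is $\beta_0(u_0+\ve w)$ times a function which is $O(\delta^{1/2}\ve^{-1/4})$ in $L^2_\gamma$. Estimating it in $L^{4/3}$ on unit discs, we get the bound $C\delta(\ve/\delta)^{1/4}\delta^{1/2}\ve^{-1/4}=C\delta^{5/4}$.

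\begin{lemma}\label{charges}
We have $\|\mathcal N(w)\|_\Y=O(\delta\ve^{-1/4})$ and
\[
\langle\mathcal N(w),\zeta\rangle=4\pi\delta\sum_im_i(w(x_i))\,\zeta(x_i)+o(\delta)\,|\zeta|_\ve .
\]
\end{lemma}

\begin{proof}
Consider the contribution of one level $c_i$, and let $\mathcal S_i=\{|u_0-c_i|\le C\ve\}$. Put $\tau=(u_0-c_i)/\ve$ and $\varrho=\min(|x-x_i|,1)+\sqrt\ve$. The area bounds give
\begin{equation}\label{moments}
\int_{\mathcal S_i}\varrho^{-q}e^{-\gamma|x|}\,dx\le C\ve^{1-q/2}\qquad(q>0).
\end{equation}
Let $\chi$ be a cutoff function at scale $\sqrt\ve$, equal to $1$ near $x_i$, and let $Z=(1-\chi)\nabla u_0/|\nabla u_0|^2$. On $\mathcal S_i$ we have $|Z|\le C\varrho^{-1}$ and $|\operatorname{div}Z|\le C\varrho^{-2}$.

Write $G$ and $G'$ for $G_i(\tau+w)$ and $G_i'(\tau+w)$. Since $Z\cdot\nabla G=G'\big((1-\chi)/\ve+Z\cdot\nabla w\big)$, an integration by parts gives, with $b=D_0\zeta$,
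\begin{equation}\label{parts}
\int\frac{G'}\ve\,b=\int\Big(\frac{\chi G'}\ve-G\operatorname{div}Z\Big)b-\int Z\cdot\big(G\nabla b+bG'\nabla w\big).
\end{equation}
The bracket in the first integral on the right is $O(\varrho^{-2})$. By \eqref{moments}, on the intersection of $\mathcal S_i$ with a unit disc,
\[
\|\varrho^{-2}\|_{L^{4/3}}+\|\varrho^{-1}\|_{L^4}+\|\varrho^{-1}\|_{L^2}\|\nabla w\|_{L^4}\le C\ve^{-1/4}.
\]
Together with the decay of $D_0$, this proves the bound in $\Y$.

Now let $|\zeta|_\ve\le1$. By \eqref{morrey} and \eqref{moments} with $q=4/3$, the last integral in \eqref{parts} is $O(\delta^{1/2})$. In the first integral on the right, the region $|x-x_i|>1$ contributes $O(\ve)$. In $B(x_i,1)$ we replace $w$ by $s=w(x_i)$, and $b$ by $b(x_i)=2F(c_i)\zeta(x_i)$. By \eqref{morrey} and \eqref{moments} with $q=3/2$, the error is $O(\delta^{1/2})$.

In the resulting integral, the region $|x-x_i|>R\sqrt\ve$ contributes $O(R^{-2})$. In the rest we put $x=x_i+\sqrt\ve z$ and let $\ve\to0$. Undoing the integration by parts, which produces a boundary term $O(R^{-2})$, we obtain $b(x_i)\int_{B_R}G_i'(Q_i+s)\,dz$. Letting $R\to\infty$ and using \eqref{mi} gives the stated formula.

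The level $-c_i$ contains no critical point. There we take $\chi=0$ and $\varrho=1$, and only error terms appear. Finally, a derivative of order $l$ in the directions $\dot w_1,\dots,\dot w_l$ replaces $G_i$ by $G_i^{(l)}$ and $b$ by $b\,\dot w_1\cdots\dot w_l$, and the same estimates apply.
\end{proof}

Let $\Pi$ be the $L^2$ projection onto $K$, and let $\mathcal G_0:\Y\to E$ be a bounded operator with $A\mathcal G_0=1-\Pi$. Define
\[
\mathcal Gh=(0,w_1)+\mathcal G_0\big((1-F''(u_0))w_1\big),\qquad w_1=(1-\Delta)^{-1}h .
\]
Then $A\mathcal G=1-\Pi$ as well, and $\mathcal G$ also acts on Dirac masses.

Let $\omega_x$ be the indicator function of $B(x,\sqrt\ve)$ divided by its area, and put $\Gamma_i=4\pi\delta\,\mathcal G\omega_{x_i}$. The kernel of $(1-\Delta)^{-1}$ has the singularity $-\frac1{2\pi}\log|x|$. So $\|\Gamma_i\|_\ve\le C$, $\Gamma_i(x_i)\to1$, and $\Gamma_i(x_l)\to0$ for $l\ne i$. We claim that
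\begin{equation}\label{expansion}
\mathcal G\mathcal R(\xi)=\sum_im_i(w(x_i))\Gamma_i+\mathcal E(\xi),\qquad\|\mathcal E(\xi)\|_\ve=o(1),
\end{equation}
and that
\begin{equation}\label{weak}
\mathcal E(\xi)=o(\delta)\quad\text{in }\mathfrak a\times W^{1,4/3}_{loc}.
\end{equation}

By \eqref{eq} it suffices to estimate $\mathcal Gh$ for $h=\mathcal N(w)-4\pi\delta\sum m_i(w(x_i))\omega_{x_i}$. By Lemma \ref{charges} and Morrey's inequality,
\[
\|h\|_\Y=O(\delta\ve^{-1/4}),\qquad\langle h,\zeta\rangle=o(\delta)|\zeta|_\ve .
\]
The first bound gives $\delta^{-1/2}\ve^{1/4}\|w_1\|_\X=O(\delta^{1/2})$. It also shows that $w_1$ oscillates by $O(\delta)$ on discs of radius $\sqrt\ve$.

In the second bound take $\zeta=(1-\Delta)^{-1}\omega_x$, for which $|\zeta|_\ve\le C/\delta$. This shows that the averages of $w_1$ on these discs are $o(1)$. Hence $\|w_1\|_\infty=o(1)$.

Next take $\zeta=(1-\Delta)^{-1}\zeta'$, with $\zeta'$ bounded in $e^{\gamma|x|}L^2$ or in $W^{-1,4}$. Then $|\zeta|_\ve\le C$, so $w_1=o(\delta)$ in $L^2_\gamma$ and in $W^{1,4/3}$. In particular the term containing $\mathcal G_0$ is $o(\delta)$ in $E$. This proves \eqref{expansion} and \eqref{weak}.

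Equation \eqref{eq} holds if and only if $\Pi\mathcal R(\xi)=0$ and $P:=\xi-\mathcal G\mathcal R(\xi)$ belongs to $T$. For $(P,s)\in\Omega$, the contraction principle gives a unique solution $\xi(P,s)$, in a large fixed ball of $\|\cdot\|_\ve$, of
\begin{equation}\label{fixed}
\xi=P+\sum_im_i(s_i)\Gamma_i+\mathcal E(\xi).
\end{equation}
It differs from $P+\sum m_i(s_i)\Gamma_i$ by $o(1)$ in $C^2(\Omega)$. Set
\[
\mathcal F_\ve(P,s)=\Big(\big(s_i-w(x_i)\big)_i,\quad\phi\mapsto\frac1{4\pi\delta}\langle\mathcal R(\xi),\phi\rangle\Big).
\]
By Lemma \ref{charges} and the values of the $\Gamma_i$, $\mathcal F_\ve\to\mathcal F$ in $C^2$.

A zero of $\mathcal F_\ve$ gives a solution of \eqref{eq}. Conversely, any solution $\xi$ near one of these equals $\xi(P,s)$ with $P=\xi-\mathcal G\mathcal R(\xi)$ and $s_i=w(x_i)$, and these depend continuously on $\xi$. By Lemma \ref{slice}, the zero set parametrizes an open subset of $\Mb_{2k}(F_\ve)$.

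The same correspondence identifies $\ker D\mathcal F_\ve$ with the Jacobi fields of the new solution modulo rigid motions. Since $D\mathcal F_\ve$ has index $d$, Lemma \ref{linear}(iii) shows that it is onto exactly when the solution is nondegenerate. This proves Proposition \ref{reduction}.\qed

We record one more property of these solutions.

\begin{lemma}\label{persist}
Let $x$ be a simple critical point of $u_0$. For small $\ve$, each solution given by Proposition \ref{reduction} has a simple critical point in $B(x,\sqrt\ve)$.
\end{lemma}

\begin{proof}
It suffices to consider $v=u_0+\ve w$. Its gradient is uniformly bounded, because $F_\ve'$ is bounded on $[-1,1]$. For any $x'$ put $\tilde w(z)=w(x'+\sqrt\ve z)$. On $B_3$ we have $\|\nabla\tilde w\|_{L^4}=O(\delta^{1/2})$, and by \eqref{chart} the Laplacian of $\tilde w$ in the rescaled metric is $O(\delta)$. So $\nabla\tilde w=O(\delta^{1/2})$ in $C^{1/2}(B_2)$. Thus $|\nabla(\ve w)|\le C\sqrt{\ve\delta}$ everywhere.

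For $x'=x$ the function $(u_0-u_0(x))/\ve$ is bounded in $C^1$ in the variable $z$. So the Laplacian of $\tilde w$ is $O(\delta)$ in $C^{1/2}(B_2)$, and $D^2(\ve w)=O(\delta^{1/2})$ on $B(x,\sqrt\ve)$. Hence $v$ has exactly one critical point in this disc, and it is nondegenerate. At all other points with $|v|=u_0(x)+O(\ve)$ we have $|\nabla u_0|\ge c\sqrt\ve$, so $\nabla v\ne0$.
\end{proof}

\section{Compact components of the moduli space}\label{sec end}

\subsection{Proof of Theorem \ref{main}}

We apply Proposition \ref{reduction} to the solution $u_0\in\M_{2k}(F_0)$ of Proposition \ref{base} and to the points $x_0,\dots,x_d$. Here $K=0$, and $P\mapsto(P(x_i))_i$ is an isomorphism of $T$ onto $\nu^\perp$. Let $s$ range over a fixed large ball, and take $\Omega$ large. The component of $\mathcal F_\ve=0$ in $\nu^\perp$ then determines $P$ as a function of $s$. One equation $\Xi_\ve(s)=0$ remains, and
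\[
\Xi_\ve(s)\longrightarrow\sum_{i=0}^d\nu_i\big(s_i-m_i(s_i)\big)\quad\text{in }C^2 .
\]
All $\nu_i$ are nonzero. By \eqref{dense} we can choose the $G_i$ so that the limit is as close as we wish to $\sum\sigma_i(s_i)$.

A compact regular level set is stable under small $C^1$ perturbations. So we obtain a compact open subset of $\Mb_{2k}(F_\ve)$, made of nondegenerate solutions and diffeomorphic to the given one. This proves (a). The choice $\sigma_0(t)=\prod_{l=1}^{2n}(t-l)$, and $\sigma_i(t)=t^2$ for $i\ge1$, gives $n$ spheres.

For (b), let the $G_i$ depend affinely on $b\in[-1,1]$, in such a way that $\Xi_\ve$ is uniformly close in $C^2$ to $|s|^2-b$ on $\{|s|\le2\}$. Then $\Xi_\ve$ is strictly convex in $s$ and positive for $|s|=2$. Its minimum is continuous in $b$, positive for $b=-1$ and negative for $b=1$. For some $b=b_\ve$ the minimum is zero, and then the zero set is a single point. The corresponding solution $u_\ve$ is isolated in $\Mb_{2k}(F_\ve)$. It is degenerate, since $D\Xi_\ve=0$ there.\qed

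\subsection{The Jacobi fields of the isolated solution}

\begin{proposition}\label{degenerate}
Let $n,M,N,k$ be as in Lemma \ref{generic}, and let $F_0\in\W$ and $\eta>0$. There are a potential $F_1$ which is $\eta$-close to $F_0$, and a solution $u_1\in\M_{2k}(F_1)$ with simple critical points $x_0,\dots,x_d,x_1^*,\dots,x_N^*$, with values less than $\eta$, such that:
\begin{itemize}
\item[(i)] $K=\R\phi$, and $\phi$ vanishes at none of these points;
\item[(ii)] $P(x_0),\dots,P(x_d)$ are linear coordinates on $T$;
\item[(iii)] on the $n$-dimensional subspace where $P(x_i)=0$ for $i\notin\{1,\dots,n\}$, the polynomials $P(x_j^*)^M$ are a basis of the forms of degree $M$.
\end{itemize}
\end{proposition}

\begin{proof}
We start from the solution in the second part of Proposition \ref{base}. We show that the isolated solution $u_\ve$ constructed above has these properties for small $\ve$. In this proof $x_i$, $x_j^*$, $T$ and $L$ refer to $u_0$. The nearby simple critical points of $u_\ve$ are given by Lemma \ref{persist}.

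\noindent{\bf Step 1.}
At the zero corresponding to $u_\ve$,
\[
D\mathcal F_\ve(\dot P,\dot s)=\big((1-m_i'(s_i))\dot s_i-\dot P(x_i)\big)_i+o(|\dot P|+|\dot s|).
\]
This map is not onto. A unit vector orthogonal to its range must approach $\pm\nu/|\nu|$, and therefore $m_i'(s_i)\to1$ for every $i$.

It follows that the kernel $T_\ve$ has dimension $d+1$, that $\dot P=o(|\dot s|)$ on it, and that $\dot s:T_\ve\to\R^{d+1}$ is an isomorphism. In particular the decaying Jacobi fields of $u_\ve$ form a line $\R\phi_\ve$.

Let $\dot\xi=(\dot a,\dot w)$ be the derivative of \eqref{fixed} along an element of $T_\ve$. Near the critical points the Jacobi field is $\Theta_\ve'(v)\dot w$, and $\dot w(x_i)=\dot s_i$. By \eqref{morrey}, its value at the critical point near $x_i$ is $\dot s_i+o(|\dot s|)$. This proves (ii).

\noindent{\bf Step 2.}
By \eqref{fixed} and \eqref{weak},
\begin{equation}\label{limit}
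\frac{\dot\xi}\delta=\frac{\dot P}\delta+4\pi\sum_i\dot s_i\,\mathcal G\delta_{x_i}+o(|\dot s|)\quad\text{in }\mathfrak a\times W^{1,4/3}_{loc}.
\end{equation}
Normalize by $|\dot s|+|\dot P|/\delta=1$. Along a subsequence, the Jacobi fields divided by $\delta$ converge to a nonzero solution of $L\Psi=4\pi\sum q_i\delta_{x_i}$, where $q=\lim\dot s$. The convergence is uniform near the $x_j^*$, where the equation has uniformly bounded coefficients.

For $\phi_\ve$ we have $\dot a=0$, so its limit $\Psi^0$ decays exponentially. Its vector $q^0$ is nonzero, because $u_0$ is nondegenerate. Green's formula gives $\sum q_i^0P(x_i)=0$ for all $P\in T$. So $q^0$ is a nonzero multiple of $\nu$.

Let $\chi$ be a cutoff function equal to $1$ near $x_i$ and supported away from the other points. Any two Jacobi fields $\phi,\psi$ of $u_\ve$ satisfy
\[
\int\nabla\chi\cdot(\phi\nabla\psi-\psi\nabla\phi)=0 .
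\]
In terms of the functions $\dot w$, the integrand only acquires the factor $\Theta_\ve'(v)^2$, which tends to $1$ uniformly. Since $W^{1,4/3}_{loc}\subset L^4_{loc}$, the identity passes to the limit. We apply it to $\Psi^0$ and any other limit $\Psi$. As $q_i^0\ne0$, we find
\begin{equation}\label{vanish}
q_i=0\quad\Longrightarrow\quad\Psi(x_i)=0 .
\end{equation}
A limit with $q=0$ would be a nonzero element of $T$ vanishing at all the $x_i$, which is impossible. Hence $|\dot P|\le C\delta|\dot s|$ on $T_\ve$.

\noindent{\bf Step 3.}
Consider the Jacobi field for which $\dot s$ is the $a$-th coordinate vector. By \eqref{limit} and \eqref{vanish}, after division by $\delta$ it converges to $-2\Psi_a$, modulo rigid motions. So the value of a general Jacobi field at the critical point near $x_j^*$ is
\[
-2\delta\Big(\sum_a\dot s_a\Psi_a(x_j^*)+o(|\dot s|)\Big).
\]
For $\phi_\ve$, suitably normalized, $\dot s\to\nu$. Statements (i) and (iii) now follow from Step 1 and Proposition \ref{base}.
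\end{proof}

\subsection{Conclusion of the proof: universality}

\begin{proof}[Proof of Theorem \ref{univ}]
We work in a large ball containing $\Sigma_f$. There we may replace $f$ by a polynomial close to it in $C^1$, of degree $M$ say. Let $k$ be as in Lemma \ref{generic}, and take $F_1$ and $u_1$ from Proposition \ref{degenerate}, with $\eta/2$ in place of $\eta$.

On $T$ we use the coordinates $y=(P(x_1),\dots,P(x_n))$ and $z$, the vector of the remaining $P(x_i)$. The linear forms $l_j(y,z)=P(x_j^*)$ are such that the $l_j(y,0)^M$ span the forms of degree $M$. By differentiation, the same is true in each lower degree. So there are polynomials $\pi_j$ in one variable with $f(y)=\sum_j\pi_j(l_j(y,0))$. Put
\[
\Xi(y,z)=\sum_j\pi_j(l_j(y,z))+\Lambda^2|z|^2 .
\]
As $\Lambda\to\infty$, $\Xi(y,z/\Lambda)\to f(y)+|z|^2$ in $C^1_{loc}$. Fix $\Lambda$ large. Then in some bounded open subset of $T$ the zero set of $\Xi$ is compact, regular and diffeomorphic to $\Sigma_f$.

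Relabel all the $r=d+1+N$ critical points as $x_1,\dots,x_r$. By construction,
\[
\Xi(P)=\sum_i\sigma_i(P(x_i))
\]
for some polynomials $\sigma_i$. Since $\phi(x_i)\ne0$, by \eqref{dense} we can choose $G_i$ such that $\phi(x_i)m_i$ is close to $\sigma_i$ in $C^2$ on a large interval. Apply Proposition \ref{reduction} to $u_1$ with the functions $\kappa G_i$, where $\kappa>0$ is small. The limit equations are
\[
s_i-\kappa m_i(s_i)=P(x_i),\qquad\sum_i\phi(x_i)\,m_i(s_i)=0 .
\]
The first $r$ equations give $s_i=P(x_i)+O(\kappa)$ in $C^1$. The last one is then a small $C^1$ perturbation of $\Xi(P)=0$. So $\mathcal F^{-1}(0)$ has a compact, regular, relatively open subset diffeomorphic to $\Sigma_f$. Fix $\kappa$. For small $\ve$ the same is true of $\mathcal F_\ve^{-1}(0)$, and the new potential is $\eta$-close to $F_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
Let $\{f\le0\}$ be a smooth regular neighborhood of $Z$ in some $\R^n$. The manifold $\Sigma_f$ bounds $B=\{f(y)+|z|^2\le0\}$, which is homotopy equivalent to $Z$. The complement in $B$ of $\{f<0\}\times\{0\}$ deformation retracts onto $\Sigma_f$, radially in $z$. The set removed has codimension $2k-2-n$. By general position, $\Sigma_f$ is connected and its inclusion in $B$ induces isomorphisms on $\pi_j$ for $j\le2k-4-n$. Theorem \ref{univ} with $k$ large completes the proof.
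\end{proof}

\end{document}
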